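\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\cS{\mathcal{S}}
\def\cF{\mathcal{F}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\ord{\operatorname{ord}}
\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}
\def\Def{\operatorname{Def}}

\title{On the smoothing components of a cusp singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{cusp singularity, smoothing component, anticanonical cycle, ample cone, scattering diagram}
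\subjclass{14B07, 14J17, 14J26}

\begin{document}

\begin{abstract}
Let $X$ be a cusp singularity of multiplicity at least four, with dual cycle $D$. We determine the smoothing components of $X$ up to analytic isomorphism. Each of them arises from the Gross--Hacking--Keel mirror family of a rational surface $Y$ with anticanonical cycle $D$, and its complete local ring is generated by the series which count affine lines in $Y-D$. It has been conjectured that a smoothing component is the space which Looijenga attaches to the action of the monodromy group on a face of the generic ample cone of $Y$. We show that this is true after normalization and false as stated. For example, every monomial space curve with pairwise coprime exponents is a smoothing component of some cusp.
\end{abstract}

\maketitle

\section*{Introduction}

By the work of Brieskorn, the base of the semiuniversal deformation of a rational double point is the quotient of a vector space by a Weyl group. Looijenga, Pinkham and M\'erindol found a similar picture for simple elliptic singularities, with theta functions in place of polynomials. For a cusp singularity $X$, the subject begins with Looijenga's paper \cite{L1}. He showed that a smoothing of $X$ can be compactified to a rational surface $Y$ on which the cycle $D=D_1+\dots+D_r$ dual to $X$ is an anticanonical divisor. For $r\le 5$ the deformation space of $X$ is smooth, and its geometry is governed by a root system in the lattice $\Lambda\subseteq H^2(Y;\Z)$ orthogonal to the $D_i$.

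For longer cycles the deformation space can have many components, and the roots no longer suffice. Friedman \cite{F1} showed that there may be none, and that an isometry which preserves them need not preserve the generic ample cone. The natural substitute for the Tits cone is the interior $\cB$ of the face of the generic nef cone lying in $\Lambda\otimes\R$, and the substitute for the Weyl group is the group $\Gamma$ of isometries preserving the generic ample cone and the $[D_i]$. Gross, Hacking and Keel \cite{GHK1}, and then Engel \cite{E}, proved that $X$ is smoothable whenever a pair $(Y,D)$ exists, and Engel and Friedman \cite{EF} showed that every deformation type of pairs occurs. A conjecture recorded by Li \cite[\S\S1, 6]{Li} predicts that the corresponding smoothing component is the \textsl{Looijenga space}, the normal partial compactification of $(\Lambda\otimes\R+i\cB)/(\Lambda\rtimes\Gamma)$ in the sense of \cite{L2}. Very recently, Park and Shin \cite{PS} counted the smoothing components and described the complement of the discriminant in each of them, as conjectured by Hacking and Keating. Their theorems do not give the analytic structure of a component at the origin, and do not say whether it is normal.

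The purpose of this paper is to determine that structure when $r\ge4$. (For $r\le 3$, $X$ is a hypersurface singularity.) Let $P$ be the monoid of elements of $\Lambda^\vee$ which are nonnegative on $\cB$. For each possible order of contact $v$ with $D$, there is a series
$$w_v=\sum_\beta N_\beta\, e^\beta\in\C[[P]]^\Gamma,$$
where $N_\beta$ is the virtual number of rational curves of class $\beta$ which meet $D$ at a single point, with contact $v$. We show in Theorem~\ref{main} that the closed subalgebra generated by the $w_v$ is the complete local ring of a smoothing component, that every smoothing component is obtained in this way, and that the family over it is the mirror family of \cite{GHK1}. The same description applies to the union of the smoothing components, so it also records how they meet. For $r\geq5$ one needs only the series which count curves tangent to some $D_i$ to order less than $-D_i^2$.

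The normalization of this algebra turns out to be all of $\C[[P]]^\Gamma$, so the conjecture above holds after normalization. Without normalization it fails. In Theorem~\ref{toric} we realize a large class of toric varieties of codimension two as smoothing components. Among them are singular curves of arbitrarily large multiplicity and a surface which is not Cohen--Macaulay.

The proof has two main steps. The first is to show that the coefficients of a scattering diagram are coordinates on the deformation space. This uses Wahl's method of deforming a singularity by lifting functions \cite{W}, and Fourier expansions as in the work of Behnke and Nakamura \cite{B, N}. The second is to recover the pair $(Y,D)$, and a point of its Looijenga space, from the values of the $w_v$, by moving to the boundary of the ample cone. We use the theorems of \cite{GHK1}, \cite{EF}, \cite{Li} and \cite{PS} as inputs. In particular, the upper bound on the number of components comes from \cite{PS}, and Proposition~\ref{space} is a fairly direct consequence of \cite{PS} and \cite{Li}. We only consider reduced structures. We also do not prove that the pair of which a component is the mirror is the same as the pair which Looijenga attaches to it; the statement about the normalization holds for either one.

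The paper is organized as follows. Section 1 collects the facts about the generic ample cone which we need. Section 2 relates scattering diagrams to deformations of $X$. In Section 3 we study the ring $\C[[P]]^\Gamma$ and the leading terms of the $w_v$. The main theorem is proved in Section 4, and Section 5 contains the examples.

\medskip
\noindent\textbf{Notation and conventions.} The ground field is $\C$. We use the same letter for a curve and its class. Artin rings are local $\C$-algebras with residue field $\C$. An \textsl{arc} of a local ring is a local homomorphism from it to $\C[[t^{1/n}]]$ for some $n$. We write $\sigma_k$ for the $k$th elementary symmetric function.

\section{Preliminaries}

Fix $r\ge4$ and integers $d_i\ge2$, $i\in\Z/r\Z$, not all equal to $2$. A \textsl{pair} is a smooth rational surface $Y$ with a labeled anticanonical cycle $D=\sum_iD_i$ such that $D_i^2=-d_i$. Deformations of pairs preserve the labels. There are finitely many deformation types \cite{F2}, and we assume that there is at least one. We always take $Y$ to be very general in its type. Then every curve on $Y$ meets $D$, and every irreducible curve of negative square not contained in $D$ is exceptional. Inside the positive cone, the nef cone is cut out by the $D_i$ and the exceptional curves, and these walls are locally finite \cite[\S2]{F1}.

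\begin{definition}
Let $\Lambda\subseteq H^2(Y;\Z)$ be the orthogonal complement of the $D_i$. Its rank $\rho=10-D^2-r$ does not depend on $Y$. Let $I=I(Y,D)$ be the torsion subgroup of $H^2(Y;\Z)/\sum_i\Z D_i$; the quotient by $I$ is $\Lambda^\vee$. Let $\cB$ be the interior, in $\Lambda_\R$, of the set of nef classes in $\Lambda_\R$. It is nonempty by \cite[Proposition 1.5]{F1}. Put
$$P=\{\beta\in\Lambda^\vee:\beta\ge0\text{ on }\cB\},\qquad h(y)=\min\{a\cdot y: 0\ne a\in P\cap\Lambda\}\quad(y\in\cB).$$
Let $\Gamma$ be the group of isometries of $H^2(Y;\Z)$ fixing the $D_i$ and preserving the nef cone. It is the monodromy group of the pair \cite[Theorem 5.15]{GHK2}.
\end{definition}

A \textsl{corner blowup} $(\widetilde Y,\widetilde D)$ is obtained by repeatedly blowing up nodes of the cycle. It has the same $\Lambda$, $I$, $\cB$ and $\Gamma$. Some corner blowup has a \textsl{toric model}: it is the blowup of a toric surface $\overline Y$ at distinct smooth points of the toric boundary \cite[Proposition 1.3]{GHK1}.

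\begin{lemma}\label{cone}
The following hold on $(Y,D)$ and on every corner blowup.
\begin{enumerate}
\item[\rm(i)] A nef class $u\in\Lambda_\Q$ lies in $\cB$ if and only if $u\cdot Z>0$ for every irreducible curve $Z\not\subseteq D$.
\item[\rm(ii)] Let $H$ be a nef real class with $H\cdot D_j>0$ for all $j$. Then $H^2>0$, and the irreducible curves orthogonal to $H$ are disjoint exceptional curves.
\item[\rm(iii)] Let $\lambda\in\cB$, and let $F=\sum_jb_jD_j$ satisfy $F\cdot D_j<0$ for all $j$, so that all $b_j>0$. There is a largest $s$ such that $\lambda-sF$ is nef. It is positive, and $\lambda-sF$ is orthogonal to some exceptional curve.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The curve $Z$ is not in the span of the $D_j$ \cite[Lemma 1.4]{F1}. So it defines a nonzero element of $P$, which is positive on the open set $\cB$. Conversely, suppose that $u\cdot Z>0$ for all $Z$. If $u^2=0$, then by Riemann--Roch a multiple of $u$ is effective. It has a component $Z\not\subseteq D$, and $u\cdot Z=0$, a contradiction. Hence $u^2>0$, and $u\in\cB$ by the local finiteness of the walls.

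(ii) Suppose that $H^2=0$. Since $K_Y\cdot H<0$, the cone theorem gives a $K_Y$-negative extremal ray orthogonal to $H$. Contracting such rays, we arrive at a ruling whose fiber $f$ satisfies $H\cdot f=0$. By the Hodge index theorem $H$ is a multiple of $f$. Then $f$ meets every $D_j$, which contradicts $f\cdot D=2$. So $H^2>0$, and the curves orthogonal to $H$ have a negative definite intersection matrix. They are therefore exceptional and disjoint.

(iii) By (i) and local finiteness, $\lambda-sF$ is nef for small $s>0$. For large $s$ it is negative on a given exceptional curve. At the threshold it has positive square by (ii), so it lies on a wall, which is not that of any $D_j$.
\end{proof}

Li \cite{Li} proved that $\Gamma$ has a rational polyhedral fundamental domain on the cone of nef effective classes. We use this in the following form.

\begin{lemma}\label{reduction}
Let $y_n$ be a sequence in $\cB$. After passing to a subsequence and applying elements of $\Gamma$, one of the following holds.
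\begin{enumerate}
\item[\rm(a)] For each $y\in\Lambda_\R$ we have $y_n-y\in\cB$ for $n\gg0$, and $h(y_n)\to\infty$.
\item[\rm(b)] There is an irreducible curve $Z\not\subseteq D$ such that $y_n\cdot Z$ is bounded, and $h(y_n)$ is bounded.
\end{enumerate}
In particular, given $y\in\cB$, the set $\{h>c\}$ lies in $\Gamma\cdot(y+\cB)$ for $c\gg0$.
\end{lemma}
\begin{proof}
We may assume that $y_n=\sum_ja_{nj}u_j$ with $a_{nj}\ge0$, for finitely many nef $u_j\in\Lambda_\Q$. We may also assume that $a_{nj}\to\infty$ for $j$ in some set $J$, and that the other $a_{nj}$ are bounded. Put $u=\sum_{j\in J}u_j$. If $u\in\cB$, then (a) holds. Otherwise $u\cdot Z=0$ for some $Z\not\subseteq D$, by Lemma~\ref{cone}(i). Then $u_j\cdot Z=0$ for $j\in J$, and (b) holds.
\end{proof}

Let $\C[[P]]$ be the ring of formal sums $\sum_{\beta\in P}a_\beta e^\beta$. For $\lambda\in\cB$, only finitely many $\beta\in P$ satisfy $\lambda\cdot\beta\le n$, and we give $\C[[P]]$ the topology defined by this degree. For a class $\beta$ on $Y$ or on a corner blowup, $e^\beta$ refers to its image in $\Lambda^\vee$.

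\begin{definition}
A \textsl{Puiseux point} is a homomorphism $q\colon\Lambda^\vee\to\C((t^{1/n}))^*$ whose \textsl{order} $\lambda=\ord\circ\, q\in\Lambda_\Q$ lies in $\cB$. We write $\bar q(\beta)\in\C^*$ for the leading coefficient of $q(\beta)$. Substituting $q(\beta)$ for $e^\beta$ defines an arc $f\mapsto f(q)$ of $\C[[P]]$.
\end{definition}

\section{Scattering diagrams and deformations}

We recall the standard model of the cusp $(X,p)$ dual to $D$; see \cite[\S7.1]{GHK1}. Define $v_i\in\Z^2$, for $i\in\Z$, by $v_0=(1,0)$, $v_1=(0,1)$ and $v_{i-1}+v_{i+1}=d_iv_i$. Define $T\in SL_2(\Z)$ by $Tv_i=v_{i+r}$. The $v_i$ span an open cone $\Sigma$, bounded by irrational eigenvectors $e_\pm$ of $T$ with eigenvalues $\alpha^{\pm1}$, $\alpha>1$. For $m=m_+e_++m_-e_-\in\Z^2$ and $x\in(\C^*)^2$, write $|x^m|=\exp(-m_+y_+-m_-y_-)$, and let
$$\Omega_c=\{x: y_+>0,\ y_->0,\ y_+y_->c\}.$$
The quotients $\Omega_c/T$ form a basis of punctured neighborhoods of $p$. Let $\cF=\varinjlim_c H^0(\Omega_c,\cO)$, with $T$ acting by $x^m\mapsto x^{Tm}$. Then $\cO_{X,p}=\cF^T$, and its elements are Laurent series with exponents in $\Sigma\cup\{0\}$. The multiplicity of $X$ is $r$. We denote by $\Def X$ the base of the semiuniversal deformation, and by $\widehat\cO$ its completed local ring.

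Put $V=(\Sigma\cap\Z^2)/T$. We represent its elements by the lattice points between the ray of $v_0$, included, and the ray of $v_r$, excluded.

\begin{definition}
A \textsl{diagram} over an Artin ring $A$ is a family $w=(w_v)_{v\in V}$ of elements of $\mathfrak m_A$, almost all zero. For $v$ primitive, define an automorphism $\theta_v$ of $\cF\otimes A$ by
$$\theta_v(x^m)=x^mf_v^{\det(m,v)},\qquad f_v=\exp\Big(\sum_{k\ge1}k\,w_{kv}\,x^{-kv}\Big).$$
Let $\Phi_w$ be the result of applying the $\theta_v$ in counterclockwise order and then $T^{-1}$. The quotient of $\Omega_c\times\Spec A$ by $\Phi_w$ is a deformation $X^*_w$ of the punctured germ $X-\{p\}$. We call $w$ \textsl{consistent} if every element of $\cO_{X,p}$ lifts to a $\Phi_w$-invariant element of $\cF\otimes A$.
\end{definition}

\begin{lemma}\label{descent}
A diagram $w$ is consistent if and only if $X_w^*$ extends to a flat deformation of $(X,p)$. In that case the ring of $\Phi_w$-invariants defines such a deformation, compatibly with base change. If $A$ embeds in a product of Artin rings over each of which $w$ is consistent, then $w$ is consistent over $A$.
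\end{lemma}
\begin{proof}
If $X_w^*$ extends, then functions lift. For the rest, choose decompositions of vector spaces $\cF=\cO_{X,p}\oplus\cF'=\cF''\oplus\mathcal H$, where $\cF''$ is the image of $T^{-1}-1$. The component $\cF'\otimes A\to\cF''\otimes A$ of $\Phi_w-1$ is bijective, since it is bijective modulo $\mathfrak m_A$. Eliminating this block identifies the invariants with the kernel of an $A$-linear map
$$\delta\colon\cO_{X,p}\otimes A\to\mathcal H\otimes A,$$
whose formation commutes with base change. Since $\mathfrak m_A$ is nilpotent, $w$ is consistent if and only if $\delta=0$. This proves the last statement. If $\delta=0$, the invariants form a free $A$-module which commutes with base change. Lifting embedding coordinates for $X$ presents it as a quotient of a convergent power series ring over $A$, and this is the required deformation.
\end{proof}

\begin{lemma}\label{firstorder}
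If $w$ is a nonzero diagram over $\C[\varepsilon]/(\varepsilon^2)$, then the deformation $X_w^*$ is nontrivial.
\end{lemma}
\begin{proof}
Write $w_v=\varepsilon a_v$. Then $\Phi_w=T^{-1}(1+\varepsilon\xi)$, where
\begin{equation}\label{xi}
\xi(x^m)=\sum_va_v\det(m,v)\,x^{m-v}.
\end{equation}
If $X^*_w$ is trivial, then $\xi=\eta-T\eta T^{-1}$ for a holomorphic vector field $\eta$ on some $\Omega_c$. Expand $\eta(x^m)=\sum_un_u(m)x^{m+u}$, where the $n_u$ are linear forms. Choose $v$ with $a_v\ne0$, and put $\ell_k=n_{-T^kv}\circ T^k$. Comparing coefficients gives $\ell_k=\ell_{k-1}$ for $k\ne0$, and $\ell_0-\ell_{-1}=a_v\det(\,\cdot\,,v)$. So $\ell_k$ is a fixed nonzero form, either for all $k\ge0$ or for all $k<0$. For these $k$, the norm of $n_{-T^kv}$ is at least a constant times $\alpha^{-|k|}$. But $\log|x^{-T^kv}|$ grows like $\alpha^{|k|}$ at every point of $\Omega_c$. Hence the Laurent series of $\eta$ diverges, a contradiction.
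\end{proof}

Let $V_0=\{kv_i: 0\le i<r,\ 1\le k<d_i\}\subseteq V$.

\begin{lemma}\label{tangent}
If $r\ge5$, every consistent diagram over $\C[\varepsilon]/(\varepsilon^2)$ is supported on $V_0$.
\end{lemma}
\begin{proof}
By the theorem of Behnke and Nakamura \cite{N}, the tangent space to $\Def X$ has dimension $\sum_i(d_i-1)=\#V_0$ when $r\geq 5$. The class of $X_w^*$ is linear in $w$. So by Lemma~\ref{firstorder} it suffices to show that a diagram supported at a single $v=kv_i\in V_0$ is consistent.

We first check that $v$ is not the sum of two linearly independent elements of $\Sigma\cap\Z^2$. Such elements could be written as $jv_{i+1}+av_i$ and $jv_{i-1}+a'v_i$ with $j\ge1$. Since all $d_l\ge2$, the linear form equal to $1$ on two consecutive $v_l$ is positive on $\Sigma$. Hence $a,a'\ge1-j$, and $k=jd_i+a+a'\ge d_i$, a contradiction.

Now let $f\in\cO_{X,p}$. With $\xi$ as in \eqref{xi}, we must solve $(T-1)g=\xi(f)$. By the above, the exponents $u=m-v$ of $\xi(f)$ lie neither on the line $\R v$ nor in $-\Sigma$. Write $\xi(f)=g_++g_-$, where the exponents of $g_\pm$ lie on the same side of $\R v$ as $e_\pm$. The exponents of $g_+$ satisfy $u_+>0$ and $-v_-<u_-<u_+v_-/v_+$. Thus $u_+$ is bounded away from zero, and for $n\ge0$
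$$|x^{T^nu}|\le|x^u|\exp\big(-u_+((\alpha^n-1)y_+-y_-v_-/v_+)\big).$$
It follows that $\sum_{n\ge0}T^ng_+$ converges locally uniformly, and by symmetry so does $\sum_{n\ge1}T^{-n}g_-$. The second sum minus the first is the required $g$.
\end{proof}

\begin{proposition}\label{embed}
Let $w$ be a consistent diagram over $A$, and suppose that the $w_v$ generate $A$ as a $\C$-algebra. Then every homomorphism $\widehat\cO\to A$ inducing the corresponding deformation is surjective. If $r\ge5$, the $w_v$ with $v\in V_0$ already generate $A$.
\end{proposition}
\begin{proof}
If $\widehat\cO\to A$ is not surjective, there is a surjection $A\to\C[\varepsilon]/(\varepsilon^2)$ which kills the maximal ideal of $\widehat\cO$. The image of $w$ is then a nonzero diagram defining the trivial deformation, contrary to Lemma~\ref{firstorder}. The second statement follows in the same way from Lemma~\ref{tangent}.
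\end{proof}

Next we recall the canonical diagram of a pair \cite[\S3.1]{GHK1}. A primitive $v\in V$ corresponds to a boundary component $D_v$ of some corner blowup. Let $\beta$ be a class on this blowup which has degree $k\geq 1$ on $D_v$ and degree $0$ on the other components. Let $N_\beta\in\Q$ be the relative Gromov--Witten invariant counting rational curves of class $\beta$ which meet the boundary at only one point. Summing over all such $\beta$, put
$$w_{kv}=\sum_\beta N_\beta e^\beta.$$
This does not depend on the blowup. If $N_\beta\ne0$, then $\beta$ is the class of a connected effective curve, and its image in $P$ is nonzero. The $N_\beta$ are deformation invariant, so $w_v\in\C[[P]]^\Gamma$. For an exceptional curve $E$, we have $N_{kE}=(-1)^{k-1}/k^2$ \cite[Proposition 5.2]{GPS}. Finally, $w_v\to0$. Indeed, if $\lambda-sF$ is ample as in Lemma~\ref{cone}, then $\lambda\cdot\beta>sF\cdot\beta$, and $F\cdot\beta$ depends only on $v$ and tends to infinity with it.

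\begin{theorem}[{\cite[Theorems 7.5, 7.7 and the proof of 7.13]{GHK1}}]\label{GHK}
Let $q$ be a Puiseux point with values in $\C((t))$. Then the diagram $(w_v(q))$ is consistent modulo every power of $t$. For some $q$, the resulting formal deformation of $X$ is a smoothing. \qed
\end{theorem}

\begin{remark}
In \cite{GHK1} the family is glued from charts $X_{i-1}X_{i+1}=z^{D_i}X_i^{d_i}f_{v_i}$, and the $z^{D_i}$ are small and nonzero. The rescaling $X_i\mapsto\tau_iX_i$, $z^\beta\mapsto z^\beta\prod_i\tau_i^{\beta\cdot D_i}$ preserves the construction. Since $(D_i\cdot D_j)$ is nondegenerate, it can be used to set all $z^{D_i}=1$, which gives the form above.
\end{remark}

Let $G=\Z^2/(T-1)\Z^2$, which is also the cokernel of the matrix $(D_i\cdot D_j)$. The $\Gamma$-invariant map $\beta\mapsto\sum_i(\beta\cdot D_i)v_i$ from $H^2(Y;\Z)/\sum_i\Z D_i$ to $G$ is injective on $I$, and we view $I$ as a subgroup of $G$. A character $\chi$ of $G$ defines an automorphism of $X$ by rescaling the $x^m$. So Theorem~\ref{GHK} also holds for the diagram $(\chi(v)w_v)$.

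\begin{definition}
Let $\cS(Y,D)\subseteq\C[[P]]^\Gamma$ be the closed subalgebra generated by the $w_v$. Form the product of the rings $\C[[P]]$, over all deformation types $(Y,D)$ and all characters $\chi$ of $G$. Let $W_v$ be the element of this product with components $\chi(v)w_v$, and let $\cS(D)$ be the closed subalgebra generated by the $W_v$.
\end{definition}

\begin{corollary}\label{surj}
The diagram $(W_v)$ defines a formal deformation of $X$ over $\cS(D)$, induced by a surjection $\widehat\cO\to\cS(D)$. Each $\chi$ gives a surjection $\cS(D)\to\cS(Y,D)$. In particular, these rings are complete Noetherian local rings.
\end{corollary}
\begin{proof}
Choose $\lambda\in\cB\cap\Lambda$ for each type. Let $A_n$ be the Artin quotient of $\cS(D)$ obtained by discarding the terms with $\lambda\cdot\beta>n$. The Puiseux points $q(\beta)=\bar q(\beta)t^{\lambda\cdot\beta}$ embed $A_n$ in a product of copies of $\C[t]/(t^{n+1})$. By Theorem~\ref{GHK} and Lemma~\ref{descent}, $(W_v)$ is consistent over $A_n$. Versality gives compatible maps $\widehat\cO\to A_n$, and they are surjective by Proposition~\ref{embed}. By Chevalley's lemma, so is the map to $\varprojlim A_n=\cS(D)$. The same lemma shows that the image in each factor is closed.
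\end{proof}

\section{Invariant series and the ample cone}

Looijenga's compactification attaches to a smoothing component $C$ a deformation type of pairs, which we call its \textsl{Looijenga type}. Let $C^s\subseteq C$ be the locus of smooth fibers. Put
$$\cD_c=\{z\in\Lambda_\R+i\cB: h(2\pi\operatorname{Im}z)>c\}.$$
Let $\cD_c^\circ$ be the complement in $\cD_c$ of the locally finite set of hyperplanes $a\cdot z=k$, where $a$ is a Looijenga root \cite[\S2]{F1} and $k\in\Z$.

\begin{theorem}[{\cite[Theorems II, III and Proposition 5.8]{PS}}]\label{PS}
Let $C$ be a smoothing component of Looijenga type $(Y,D)$.
\begin{enumerate}
\item[\rm(i)] There are exactly $\#I(Y,D)$ smoothing components of this type.
\item[\rm(ii)] For $c\gg0$ there are open sets $U_c\subseteq C^s$ and compatible isomorphisms $U_c\cong\cD_c^\circ/(\Lambda\rtimes\Gamma)$, under which $\cD_c^\circ/\Lambda$ is the covering space of markings of $H^2$. Each $U_c$ contains the intersection of $C^s$ with a neighborhood of $0$, and each such intersection contains some $U_c$. \qed
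\end{enumerate}
\end{theorem}

In particular, every smoothing component has dimension $\rho$. Call a series $\sum a_\beta e^\beta\in\C[[P]]$ \textsl{convergent} if $\sum|a_\beta|\exp(-\beta\cdot y)<\infty$ for some $y\in\cB$. The convergent $\Gamma$-invariant series are the Fourier expansions of the holomorphic germs at the cusp of the Looijenga space, and we take this as the definition of that germ.

\begin{proposition}\label{space}
Let $(Y,D)$ be a pair.
\begin{enumerate}
\item[\rm(i)] The convergent $\Gamma$-invariant series form the local ring of a normal analytic germ $\cL(Y,D)$ of dimension $\rho$. It is the normalization of every smoothing component of Looijenga type $(Y,D)$.
\item[\rm(ii)] The completion of this ring is $\C[[P]]^\Gamma$.
\item[\rm(iii)] There is a nonzero ideal $\mathfrak d\subseteq\C[[P]]^\Gamma$ such that every arc which does not kill $\mathfrak d$ is given by a Puiseux point. Every arc is a $t$-adic limit of such arcs.
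\end{enumerate}
\end{proposition}
\begin{proof}
By \cite[Theorem 0.2]{EF}, there is a smoothing component $C$ of type $(Y,D)$, after a relabeling of $D$ which does not affect $\Lambda$, $\cB$ or $\Gamma$. The local ring $\cO^\nu$ of its normalization $C^\nu$ is the ring of germs at $0$ of bounded holomorphic functions on $C^s$. By Theorem~\ref{PS} and the Riemann extension theorem, these are the bounded $\Lambda\rtimes\Gamma$-invariant holomorphic functions on some $\cD_c$.

Such a function has a Fourier series $\sum_{\beta\in\Lambda^\vee}a_\beta\exp(2\pi i\beta\cdot z)$. Since it is bounded and $\cD_c+i\cB\subseteq\cD_c$, only $\beta\in P$ can occur. Conversely, an invariant series which converges at $y$ is bounded over $\Gamma\cdot(y+\cB)$, and hence on some $\cD_c$ by Lemma~\ref{reduction}. This proves (i). The sum of the $e^\beta$ over any $\Gamma$-orbit in $P$ is convergent. So $\cO^\nu$ is dense in $\C[[P]]^\Gamma$, and by Chevalley's lemma the induced map $\widehat\cO{}^\nu\to\C[[P]]^\Gamma$ is surjective.

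Choose a resolution of $C^\nu$ which is an isomorphism over $C^s$, and in which the complement of $C^s$ is a normal crossings divisor. Near a point over $0$, take coordinates $s_1,\dots,s_\rho$ in which this divisor is $s_1\cdots s_k=0$. Let $g_1,\dots,g_k\in\Gamma$ be the local monodromies. If all $n_i>0$, then $\prod g_i^{n_i}$ is the monodromy on $H^2(Y;\Z)$ of a one-parameter smoothing of $X$, and so has finite order \cite[Theorem 0.5(i)]{EF}. As the $g_i$ commute, each has finite order.

After extracting roots of $s_1,\dots,s_k$, we therefore obtain a holomorphic map $q$ from the complement of the divisor to $\cD_c/\Lambda\subseteq\Hom(\Lambda^\vee,\C^*)$. For $\beta\in P$ the function $q(\beta)$ is bounded and nowhere zero. Hence
$$q(\beta)=(\text{unit})\cdot\prod_is_i^{\lambda_i\cdot\beta}$$
for certain $\lambda_i\in\Lambda$. Since $h\to\infty$ as we approach $0\in C$, every $\sum n_i\lambda_i$ with all $n_i>0$ is positive on $P-\{0\}$. It thus lies in $\cB$, by Lemma~\ref{cone}(i). The pullback of $\sum a_\beta e^\beta\in\cO^\nu$ is $\sum a_\beta q(\beta)$, and by Cauchy's formula this is also an identity of formal power series in the $s_i$.

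Let $\mathfrak d$ be the ideal of the complement of $C^s$. Every arc of $\widehat\cO{}^\nu$ lifts to one of the charts above. If it does not kill $\mathfrak d$, substituting it into $q$ gives a Puiseux point which induces it. Any arc can be perturbed in the chart, to arbitrarily high order, so that it leaves the divisor. Finally, $\widehat\cO{}^\nu$ is a domain, so a nonzero element is nonzero on some arc which does not kill $\mathfrak d$. That arc factors through $\C[[P]]^\Gamma$. Hence $\widehat\cO{}^\nu\to\C[[P]]^\Gamma$ is injective, and (ii) and (iii) follow.
\end{proof}

We now compare $\cS(Y,D)$ with $\C[[P]]^\Gamma$. Let $(\widetilde Y,\widetilde D)$ be a corner blowup, and let $v(j)\in V$ correspond to the component $\widetilde D_j$. Define $c_{jk}\in\cS(Y,D)$ by
$$1+\sum_{k\ge1}c_{jk}u^k=\exp\Big(\sum_{k\ge1}k\,w_{kv(j)}u^k\Big).$$

\begin{lemma}\label{leading}
Let $\lambda\in\cB$, and suppose that $H=\lambda-\sum_jb_j\widetilde D_j$ is nef and positive on every $\widetilde D_j$. Let $E_{j1},\dots,E_{jn_j}$ be the exceptional curves which are orthogonal to $H$ and meet $\widetilde D_j$. Then
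$$c_{jk}=\sigma_k(e^{E_{j1}},\dots,e^{E_{jn_j}})+(\text{terms $e^\beta$ with }\lambda\cdot\beta>kb_j),$$
and $\lambda\cdot E_{jl}=b_j$.
\end{lemma}
\begin{proof}
If $\beta$ contributes to $w_{kv(j)}$, then $\lambda\cdot\beta=H\cdot\beta+kb_j\ge kb_j$. If equality holds, then $\beta$ is a connected curve orthogonal to $H$, so $\beta=kE_{jl}$ for some $l$ by Lemma~\ref{cone}(ii). Since $N_{kE}=(-1)^{k-1}/k^2$, these classes contribute the factor $\prod_l(1+e^{E_{jl}}u)$.
\end{proof}

For $k=n_j$ the leading part is a single monomial, so it cannot cancel at a Puiseux point. This is the basis of the next two results.

\begin{proposition}\label{finite}
The ring $\C[[P]]^\Gamma$ is finite over $\cS(Y,D)$. Hence $\cS(Y,D)$ has dimension $\rho$.
\end{proposition}
\begin{proof}
Both rings are complete Noetherian local rings. So it is enough to show that the ideal $\mathfrak a\subseteq\C[[P]]^\Gamma$ generated by the $w_v$ is primary to the maximal ideal $\mathfrak m$. Otherwise, some arc kills $\mathfrak a$ but not $\mathfrak m$. By Proposition~\ref{space}(iii), there are then Puiseux points $q_n$ along which the order of $\mathfrak m$ is bounded, while the order of $\mathfrak a$ tends to infinity. If $\lambda_n$ is the order of $q_n$, it follows that $h(\lambda_n)$ is bounded. By Lemma~\ref{reduction}, we may assume that $\lambda_n\cdot Z$ is bounded for some irreducible curve $Z\not\subseteq D$.

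Fix $F=\sum_jb_jD_j$ as in Lemma~\ref{cone}(iii), and let $s_n$ be the largest number such that $\lambda_n-s_nF$ is nef. Since $F\cdot Z>0$, the $s_n$ are bounded. For some $j$, the number $k$ of exceptional curves which meet $D_j$ and are orthogonal to $\lambda_n-s_nF$ satisfies $1\le k\le b_2(Y)$. By Lemma~\ref{leading}, $c_{jk}(q_n)$ has order exactly $ks_nb_j$, which is bounded. This is a contradiction, since $c_{jk}\in\mathfrak a$.
\end{proof}

Fix a toric model $\widetilde Y\to\overline Y$, and let $E_{j1},\dots,E_{jn_j}$ be its exceptional curves meeting $\widetilde D_j$. Their classes generate $H^2(\widetilde Y;\Z)/\sum_j\Z\widetilde D_j$. Let $\overline H$ be the pullback of an ample divisor on $\overline Y$, and write its orthogonal projection to $\Lambda_\Q$ as
\begin{equation}\label{lambda}
\lambda=\overline H+F,\qquad F=\sum_jb_j\widetilde D_j.
\end{equation}
Then $F\cdot\widetilde D_j<0$ and $b_j>0$ for all $j$, so $\lambda\in\cB$ by Lemma~\ref{cone}(i).

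\begin{proposition}\label{recover}
Let $q$ be a Puiseux point of order $\lambda$ such that, for each $j$, the numbers $\bar q(E_{jl})$ are distinct. Let $q'$ be a Puiseux point for a pair $(Y',D')$, with series $w'_v$, and let $\chi,\chi'$ be characters of $G$. Suppose that
$$\chi(v)\,w_v(q)=\chi'(v)\,w_v'(q')\quad\text{for all }v\in V.$$
Then $(Y',D')$ is deformation equivalent to $(Y,D)$. If $Y'=Y$, then $\chi$ and $\chi'$ agree on $I$. If in addition $\chi=\chi'$, then $q'=q\circ\gamma$ for some $\gamma\in\Gamma$.
\end{proposition}
\begin{proof}
Make the same corner blowups on $Y'$, and use the same letter $F$ for the corresponding divisor on $\widetilde Y'$. By hypothesis,
\begin{equation}\label{equal}
\chi(v(j))^kc_{jk}(q)=\chi'(v(j))^kc'_{jk}(q').
\end{equation}
Let $\lambda'$ be the order of $q'$, and let $s$ be the largest number such that $\lambda'-sF$ is nef. By Lemmas~\ref{cone}(iii) and \ref{leading}, some $c'_{jk}(q')$ has order exactly $ksb_j$. By Lemma~\ref{leading} applied to $\overline H$, $c_{jk}(q)$ has order at least $kb_j$. Hence $s\ge1$, and $H'=\lambda'-F$ is nef.

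Let $E'_{jl}$ be the exceptional curves orthogonal to $H'$ which meet $\widetilde D_j'$. Comparing the coefficients of $t^{kb_j}$ in \eqref{equal} gives
\begin{equation}\label{poly}
\prod_l\big(1+\chi(v(j))\,\bar q(E_{jl})\,u\big)=\prod_l\big(1+\chi'(v(j))\,\bar q'(E'_{jl})\,u\big).
\end{equation}
So there are exactly $n_j$ curves $E'_{jl}$ for each $j$. They are all disjoint. Contracting them gives a pair with the same self-intersection sequence as the boundary of $\overline Y$. Such a pair is toric \cite{F2}, and hence is isomorphic to $\overline Y$ with its labeled boundary. Thus $\widetilde Y$ and $\widetilde Y'$ are blowups of $\overline Y$ at the same number of points on each boundary component. Moving these points gives a deformation equivalence, which can be chosen to take $E_{jl}$ to $E'_{jl}$ for any given ordering of the latter.

Now suppose that $Y'=Y$, and choose the ordering so that the factors in \eqref{poly} match. The resulting isometry lies in $\Gamma$. After composing $q'$ with it, we may assume that $E_{jl}'=E_{jl}$. Then $\lambda'=\lambda$, since both have degree $b_j$ on $E_{jl}$. The image of $E_{jl}$ in $G$ is $v(j)$. So \eqref{poly} says that the characters $\chi\bar q$ and $\chi'\bar q'$ of $H^2(\widetilde Y;\Z)/\sum_j\Z\widetilde D_j$ agree on a set of generators. Since $\bar q$ and $\bar q'$ are trivial on $I$, we get $\chi|I=\chi'|I$.

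Finally suppose that $\chi=\chi'$, so that $\bar q=\bar q'$. Put $\zeta_{jl}=t^{-b_j}q(E_{jl})$, and define $\zeta'_{jl}$ similarly. By Lemma~\ref{leading},
$$t^{-kb_j}c_{jk}(q)=\sigma_k(\zeta_{j1},\dots,\zeta_{jn_j})+\Psi_{jk}(\zeta),$$
where each term of $\Psi_{jk}$ is a positive power of $t$ times a Laurent monomial in $\zeta$. The same formula holds for $q'$ and $\zeta'$. Suppose that $\zeta\ne\zeta'$, and let $\mu>0$ be the least order of the differences $\zeta_{jl}-\zeta'_{jl}$. The Jacobian of the $\sigma_k$ is a Vandermonde determinant, which is a unit by the hypothesis on $\bar q$. So for some $j$ and $k$, the two values of $\sigma_k$ differ in order exactly $\mu$. The two values of $\Psi_{jk}$ differ in order greater than $\mu$. This contradicts \eqref{equal}, and hence $q'=q$.
\end{proof}

\section{Smoothing components}

We can now prove the main result.

\begin{theorem}\label{main}
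Let $X$ be a smoothable cusp singularity of multiplicity $r\ge4$, with dual cycle $D$.
\begin{enumerate}
\item[\rm(i)] The completed local ring of the reduced union of the smoothing components of $X$ is $\cS(D)$, and the semiuniversal family over it is the deformation defined by the diagram $(W_v)$. The components correspond bijectively to deformation types $(Y,D)$ together with a character of $I(Y,D)$. The completed local ring of such a component is $\cS(Y,D)$.
\item[\rm(ii)] The normalization of $\cS(Y,D)$ is $\C[[P]]^\Gamma$. Hence the normalization of the component is isomorphic to the Looijenga space $\cL(Y,D)$.
\item[\rm(iii)] If $r\ge5$, then $\cS(D)$ is topologically generated by the $W_{kv_i}$ with $1\le k<d_i$, and $\cS(Y,D)$ by the corresponding $w_{kv_i}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\lambda$ be as in \eqref{lambda}. Given a nonzero $f\in\cS(Y,D)$, the Puiseux point $q(\beta)=\bar q(\beta)t^{\lambda\cdot\beta}$, for a general $\bar q\in\Hom(\Lambda^\vee,\C^*)$, satisfies $f(q)\ne0$. It also satisfies the hypothesis of Proposition~\ref{recover}, because $E_{jl}-E_{jl'}$ is a nonzero element of $\Lambda$ for $l\neq l'$.

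We begin with (ii). By Proposition~\ref{finite}, $\cS(Y,D)\subseteq\C[[P]]^\Gamma$ is a finite extension of domains, say of degree $n$. Choose a nonzero $f\in\mathfrak d\cap\cS(Y,D)$ such that the extension is \'etale after inverting $f$, and choose $q$ as above. The arc of $\cS(Y,D)$ defined by $q$ has exactly $n$ extensions to $\C[[P]]^\Gamma$. By Proposition~\ref{space}(iii), each of them is given by a Puiseux point $q'$. By Proposition~\ref{recover}, $q'$ lies in the $\Gamma$-orbit of $q$. So all the extensions coincide, and $n=1$. Since $\C[[P]]^\Gamma$ is the completion of a normal analytic local ring, it is normal. The last statement of (ii) follows from Artin's theorem that formally isomorphic analytic germs are isomorphic.

For (i), let $\mathfrak p(Y,\chi)$ be the kernel of the surjection $\widehat\cO\to\cS(D)\to\cS(Y,D)$ of Corollary~\ref{surj}. It is a prime ideal of dimension $\rho$, and by Theorem~\ref{GHK} it does not lie in the discriminant. Every smoothing component has dimension $\rho$, and irreducible analytic germs remain irreducible on completion. Hence $\mathfrak p(Y,\chi)$ is the ideal of a smoothing component.

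Suppose that $\mathfrak p(Y,\chi)=\mathfrak p(Y',\chi')$. Then there is an isomorphism $\cS(Y',D')\to\cS(Y,D)$ taking $\chi'(v)w_v'$ to $\chi(v)w_v$. Let $f$ be the image of a nonzero element of $\mathfrak d'\cap\cS(Y',D')$, and choose $q$ as above. The resulting arc of $\cS(Y',D')$ extends to $\C[[P']]^{\Gamma'}$ by Proposition~\ref{finite}, and the extension is given by a Puiseux point $q'$. By Proposition~\ref{recover}, the two types are equal and $\chi|I=\chi'|I$.

Every character of $I$ extends to $G$. So we have found at least $\sum\#I(Y,D)$ distinct smoothing components, where the sum is over all deformation types. By Theorem~\ref{PS}(i), there are at most this many. Thus we have found all of them, and $\mathfrak p(Y,\chi)$ depends only on the type and on $\chi|I$. The kernel of $\widehat\cO\to\cS(D)$ is the intersection of the $\mathfrak p(Y,\chi)$, which proves (i).

Finally, (iii) follows by applying Proposition~\ref{embed} to the Artin quotients $A_n$ in the proof of Corollary~\ref{surj}.
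\end{proof}

\begin{corollary}
If the component corresponding to $(Y,D)$ is normal, then every element of $P$ is the image of an effective divisor on $Y$.
\end{corollary}
\begin{proof}
In this case $\cS(Y,D)=\C[[P]]^\Gamma$ contains the sum over the $\Gamma$-orbit of any $\beta\in P$. But only images of effective classes occur as exponents in $\cS(Y,D)$.
\end{proof}

\begin{remark}
Part (iii) has an enumerative consequence. For $r\ge5$, each $w_v$ is a power series in the finitely many $w_{kv_i}$ with $k<d_i$. The same power series can be used for all surfaces $Y$ with the given cycle $D$.
\end{remark}

\section{Some examples}

Let $u_1,\dots,u_n\in\Z^2$ be primitive and pairwise linearly independent. Assume that they generate $\Z^2$, and that $\sum_ja_ju_j=0$ for some integers $a_j>0$. Embed $\Z^2$ in $\Z^n$ by $m\mapsto(\langle m,u_j\rangle)_j$, and let $M$ be the image of $\Z_{\geq0}^n$ in $\Z^n/\Z^2$. Then $\Spec\C[M]$ is a toric subvariety of $\C^n$ of codimension two. It passes through the origin and need not be normal.

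\begin{theorem}\label{toric}
There are infinitely many cusp singularities which have a smoothing component isomorphic to the germ of $\Spec\C[M]$ at the origin.
\end{theorem}
\begin{proof}
Let $N$ be a large integer divisible by all of the $|u_j|^2$. Let $J$ be rotation through a right angle, and put $Q=N+J$. Then $Q$ is a similarity of determinant $N^2+1$. Each $Qu_j$ is primitive: a common divisor of its coordinates divides $\det(u_j,Qu_j)=|u_j|^2$, hence divides $N$, and hence divides $Ju_j$.

Let $\overline Y$ be a smooth projective toric surface whose fan contains the rays through the $Qu_j$. Blow up a very general point on each of the corresponding $n$ boundary components. We obtain $(\widetilde Y,\widetilde D)$, with exceptional curves $E_1,\dots,E_n$. The components of $\widetilde D$ are linearly independent, and the quotient of $H^2(\widetilde Y;\Z)$ by their span is the cokernel of $m\mapsto(\langle m,Qu_j\rangle)_j$. Thus $\#I=N^2+1$ and $\Lambda^\vee=\Z^n/\Z^2$, and the $E_j$ generate the monoid $M$.

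There is a lattice polygon with inner normals $Qu_j$ and edges of lattice length $a_j$. If $L$ is the corresponding nef divisor, then $L-\sum_ja_jE_j\in\Lambda$. Its square $L^2-\sum_ja_j^2$ is positive for large $N$, since $L^2$ is proportional to $N^2+1$. So $\widetilde D$ is negative definite. Contract its exceptional components to obtain a minimal cycle $D$ on a surface $Y$. If $D$ had at most three components, then by \cite[I (1.1)]{L1} each of them would meet an exceptional curve, and $I$ would be trivial. Hence $r\ge4$. By Theorem~\ref{main}, it remains to show that $\cS(Y,D)=\C[[M]]$.

We claim that the class of every irreducible curve $Z$ on $\widetilde Y$ maps into $M$. We may assume that $Z$ is the closure of the zero set of a Laurent polynomial. Let $\Delta$ be the image of its Newton polygon under the transpose of $Q$. Put $\nu_j=\min_\Delta\langle\,\cdot\,,u_j\rangle$ and $\mu_j=Z\cdot E_j$. The polynomial vanishes to order $\nu_j+\mu_j$ along $E_j$. So for every $m\in\Z^2$,
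$$Z=\sum_j\big(\langle m,u_j\rangle-\nu_j-\mu_j\big)E_j\quad\text{in }\Lambda^\vee,$$
and we must choose $m$ to make the coefficients nonnegative. If all $\mu_j=0$, take a vertex of $\Delta$. Otherwise let $\mu_k\geq 1$ be the largest of the $\mu_j$. The face of the Newton polygon with inner normal $Qu_k$ has lattice length at least $\mu_k$. Hence $\Delta$ contains a segment perpendicular to $u_k$ of Euclidean length at least $\mu_kN^2$.

No other $u_j$ is parallel to $u_k$. Therefore the smallest polygon with inner normals among the $u_j$ which contains such a segment has nonempty interior. By scaling, it contains a disc of radius $c\mu_kN^2$, where $c>0$ depends only on $u_1,\dots,u_n$. If $m$ is a lattice point within distance $1$ of the center, then $\langle m,u_j\rangle-\nu_j\ge c\mu_kN^2-1\ge\mu_k$ for all $j$, provided that $cN^2\ge2$. This proves the claim, and so $\cS(Y,D)\subseteq\C[[M]]$.

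Conversely, take $\lambda$ as in \eqref{lambda}. By Lemma~\ref{leading}, for each $j$ the ring $\cS(Y,D)$ contains an element equal to $e^{E_j}$ plus terms of higher $\lambda$-degree. By successive approximation, these elements topologically generate $\C[[M]]$. Finally, the cusp just constructed has at least $N^2+1$ smoothing components, so infinitely many different cusps arise as $N$ varies.
\end{proof}

\begin{example}
Let $a,b,c$ be pairwise coprime positive integers, and let $u_1,u_2,u_3$ be the images of the standard basis in $\Z^3/\Z(a,b,c)\cong\Z^2$. The smoothing component is the monomial curve $t\mapsto(t^a,t^b,t^c)$, of multiplicity $\min(a,b,c)$. The Looijenga space is a disc. For $(a,b,c)=(2,3,5)$, the component is the plane curve $y^2=x^3$.
\end{example}

\begin{example}
Take the vectors $(1,2)$, $(-1,-3)$, $(-1,1)$, $(1,0)$. Then
$$\C[M]=\C[s^4,s^3t,st^3,t^4].$$
The smoothing component is the cone over a smooth rational quartic curve in $\mathbb P^3$, which is not Cohen--Macaulay. The Looijenga space is the cone over the rational normal quartic.
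\end{example}

\end{document}
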